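\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\An}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bn}{\mathrm{bn}}
\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Tet}{\mathrm{Tet}}
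\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\sq}{\mathsf q}
\newcommand{\bt}{\mathbf t}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{A derived Turaev--Viro theory from Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the dg categories that Hogancamp, Rose and Wedrich attach to bordered surfaces to a theory defined on all compact oriented surfaces and $3$-manifolds, with gluing formulas and homotopy coherent actions of diffeomorphism groups. For an irreducible $3$-manifold with non-empty boundary, the homology is finite-dimensional in each quantum degree exactly when there is no incompressible torus, and its Euler characteristic is then a Turaev--Viro state sum at generic $q$. For cusped manifolds, a reduced version categorifies the 3D index at the zero peripheral class. It follows that this series is the same for all $1$-efficient triangulations.
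\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Temperley--Lieb category determines the $\mathfrak{sl}_2$ Turaev--Viro theory. It is categorified by the monoidal bicategory $\bn$ of dotted cobordisms that underlies Khovanov homology \cite{BN}. One therefore expects $\bn$ to give a field theory with dg categories for surfaces and chain complexes for $3$-manifolds.

Hogancamp, Rose and Wedrich \cite{HRW} built the part of this theory that concerns surfaces without closed components. Their main theorem attaches dg categories $\cC(\Sigma,p)$ to such a surface, together with bimodules for tangles along marked boundary intervals. They conjectured an extension to certain $3$-manifolds \cite[\S1.3.3]{HRW} and a coherent action of the full diffeomorphism group \cite[\S4.8]{HRW}.

In this paper we remove the restriction on the surface, construct the extension for all compact oriented $3$-manifolds, and obtain the coherent action on the dg categories. We then ask when the new complexes are finite, and what they categorify.

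\subsection{The invariants}
Let $M$ be a compact oriented $3$-manifold and $c\subset\partial M$ a closed $1$-manifold. Consider surfaces with boundary $c$ in the complement of finitely many balls in $M$, and place Khovanov's TQFT on the circles where the surface meets the balls. Enlarging the balls gives maps between these modules. The homotopy colimit is a graded complex $Z(M;c)$, and we write $Z(M)=Z(M;\emptyset)$.

\begin{thm}[Proposition \ref{prop:basic} and Theorems \ref{thm:glue}, \ref{thm:diff}, \ref{thm:compare}]\label{thm:A}
Over any commutative ring, every compact oriented surface $\Sigma$, closed or not, with a finite set $p\subset\partial\Sigma$, has a dg category $\cD(\Sigma,p)$. Its objects are tangles, and its morphism complexes are the complexes $Z$ of $\Sigma\times I$. Moreover:
\begin{enumerate}
\item $H_0Z(M;c)$ is the Bar-Natan skein module of $(M,c)$.
\item Gluing $3$-manifolds along a surface $Y$ corresponds to the derived tensor product over $\cD(Y,p)$.
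\item The topological groups $\mathrm{Diff}^+(\Sigma,p)$ and $\mathrm{Diff}^+(M,c)$ act homotopy coherently on $\cD(\Sigma,p)$ and $Z(M;c)$.
\item If $\Sigma$ has no closed component, then $\cD(\Sigma,p)$ is quasi-equivalent to $\cC(\Sigma,p)$, compatibly with the bimodules of boundary tangles and their composition.
\end{enumerate}
\end{thm}

\subsection{Finiteness and decategorification}
Now work over a field. A graded complex is \emph{locally finite} if its homology has finite total dimension in each $q$-degree and vanishes in sufficiently negative $q$-degrees. It then has an Euler characteristic $\chi_q\in\Z((q))$.

\begin{thm}[\S\ref{s:finite}]\label{thm:B}
Let $M$ be connected and irreducible, with non-empty boundary. The following are equivalent:
\begin{enumerate}
\item $Z(M;c)$ is locally finite for every $c$.
\item $H_0Z(M)$ is finite-dimensional in $q$-degree zero.
\item $M$ contains no incompressible torus, boundary-parallel or otherwise.
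\end{enumerate}
In this case $\chi_qZ(M;c)$ is the Turaev--Viro state sum $\sum_n\TV(n)$, defined in \eqref{eq:TV}, of a suitable handle decomposition.
\end{thm}

In particular, a closed surface of genus $g\ge2$ has locally finite morphism complexes. The endomorphism complex of its empty tangle has Euler characteristic $\sum_{n\ge1}[n]^{2-2g}$, where $[n]=(q^n-q^{-n})/(q-q^{-1})$.

Torus boundary components can be dealt with as follows. Adding a parallel copy of such a component is an endomorphism of $Z(M)$, and these endomorphisms commute. Let $\widehat Z(M)$ be their iterated cone. It has a summand $\widehat Z_0(M)$ formed by the surfaces whose mod $2$ homology class comes from the boundary tori. Call an ideal triangulation \emph{$1$-efficient} if its only connected closed normal surfaces with $\chi\ge0$ are vertex-linking tori. Every cusped hyperbolic manifold has such a triangulation \cite{GHRS}.

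\begin{thm}[\S\ref{s:index}]\label{thm:C}
Let $\cT$ be a $1$-efficient ideal triangulation of $M$. Then $\widehat Z(M)$ is locally finite.
\begin{enumerate}
\item If no component of $\partial M$ is a torus, then $\widehat Z(M)=Z(M)$, and its Euler characteristic is the Turaev--Viro state sum \eqref{eq:TVtri} of $\cT$.
\item If every component of $\partial M$ is a torus, then $\chi_q\widehat Z_0(M)$ is the 3D index $I_{\cT}(0)$ of Dimofte--Gaiotto--Gukov, in the variable $\sq^{1/2}=-q$.
\end{enumerate}
\end{thm}

Since $\widehat Z_0(M)$ is defined without a triangulation, we obtain:

\begin{cor}\label{cor:inv}
All $1$-efficient ideal triangulations of a $3$-manifold with torus boundary have the same 3D index $I_{\cT}(0)$.
\end{cor}

\begin{rem}
Three things are not done here. Theorem \ref{thm:A} covers closed $3$-manifolds, but our finiteness argument does not treat $3$-handles, and we do not know whether $Z(M)$ is locally finite for closed hyperbolic $M$. We do not treat the index at non-zero peripheral classes. Finally, we do not assemble the invariants into a functor on a higher bordism category.
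\end{rem}

\subsection{Relation to other work}

\subsubsection{Skein modules and blob homology}
The underived skein modules are due to Asaeda--Frohman \cite{AF} and Kaiser \cite{Kai}, and Goertz \cite{Goe} organized them into a TQFT. Our definition of $Z$ is a topologized form of the blob complex of Morrison--Walker \cite{MW}, phrased using the input balls of \cite{MWW}. Parts (1)--(3) of Theorem \ref{thm:A} have general counterparts in \cite{MW}. We prove them directly, by the cutting method of \cite{GRW}, in the form needed for part (4) and for Theorems \ref{thm:B} and \ref{thm:C}. Bai \cite{Bai} has developed a derived theory for skein modules of graphs, in place of surfaces.

\subsubsection{Projectors}
Our main tool is a filtration by the number of times a surface crosses the $2$-handles. It is modeled on the through-degree filtrations of \cite{CH} and \cite[\S6]{HRW}. The stabilization in Lemma \ref{lem:stable} is of the kind found by Rozansky \cite{Roz} for tails of colored Khovanov homology.

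\subsubsection{State sums and the 3D index}
Frohman and Kania-Bartoszynska \cite{FKB} studied the state sum at generic $q$ as a sum over surfaces. Garoufalidis and van der Veen \cite{GvdV} identified their limit with the 3D index \cite{DGG}, whose relation to normal surfaces is developed in \cite{GHHR}. Theorem \ref{thm:C} lifts these series to homology. Invariance of the index was known for triangulations derived from the Epstein--Penner decomposition \cite{GHRS} and for those with strict angle structures \cite{GK}. The general case is described as open in \cite{CHR}.

\section{Background}

\subsection{Conventions}\label{ss:conv}
The ground ring $\kk$ is a field in \S\ref{ss:proj}, \S\ref{ss:quot} and from \S\ref{s:state} onwards. Complexes are homologically graded, and $q^s$ raises their second grading by $s$. We write $C\ge d$ if the homology of $C$ lies in $q$-degrees at least $d$. A \emph{$d$-equivalence} is a map whose cone is $\ge d$. Tensor products over dg categories are derived, and are computed by the bar construction. We regard simplicial modules as complexes, and use the shuffle map to compare the two kinds of tensor product.

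Manifolds are smooth. Ambient surfaces and $3$-manifolds are oriented, and their submanifolds are neat and unoriented. Spaces of submanifolds carry the $C^\infty$ topology, in which every point has a contractible open neighborhood. We use two standard facts. First, by isotopy extension, forgetting part of a configuration of submanifolds is a fibration, and so is taking its trace on a transverse hypersurface. Second, by uniqueness of collars, weak homotopy types do not change if we round or introduce corners, or require submanifolds transverse to a hypersurface to be \emph{flat} along it. Here flat means tangent to infinite order to the product on the trace. We impose flatness whenever we glue.

\begin{prop}[{\cite[Theorem 6.2]{GRW}}]\label{prop:flag}
Let $X_\bullet\to X$ be an augmented semi-simplicial space. Suppose that $X_r$ is an open subset of the $(r+1)$-fold fiber product of $X_0$ over $X$, and consists of the tuples with $(v_i,v_j)\in X_1$ for all $i<j$. Suppose that $X_0\to X$ is onto and has a local section through every point. Suppose finally that for any finitely many $v_i$ in one fiber, that fiber contains a $v$ with all $(v_i,v)\in X_1$. Then $\|X_\bullet\|\to X$ is a weak equivalence.
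\end{prop}

\subsection{Bar-Natan categories}
Let $A=\kk[x]/(x^2)$ be Khovanov's Frobenius algebra, with $1$ and $x$ in degrees $-1$ and $1$. Put $\Kh(c)=A^{\otimes\pi_0(c)}$. An orientable cobordism $W$ induces a map of degree $-\chi(W)$.

The skein module $\Sk(M;c)$ is spanned by isotopy classes of dotted surfaces with boundary $c$, modulo the sphere, two-dot and neck-cutting relations of \cite{BN} applied inside balls. Since orientability is not a local condition, we allow one-sided surfaces. The skein module of a ball is $\Kh(c)$. The category $\bn(\Sigma,p)$ has tangles with boundary $p$ as objects, and the modules $q^{|p|/2}\Sk(\Sigma\times I;S\cup(p\times I)\cup T)$ as morphisms. A trivial circle is isomorphic to $(q+q^{-1})\emptyset$; we call this \emph{delooping}.

For circle-free tangles $t,u$ with the same boundary and $m$ arcs in a union of disks, let $\dist(t,u)$ be $m$ minus the number of circles in $t\cup u$. This is the least number of reconnections of two arcs that turn one matching into the other. Hence $\dist$ is a metric, and replacing $t$ by $u$ in a closed diagram changes the number of circles by at most $\dist(t,u)$. We have $\bn(t,u)\ge\dist(t,u)$, and the identity spans the degree zero part of $\bn(t,t)$.

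\subsection{Projectors and networks}\label{ss:proj}
Let $\bn_n^n$ be the category of the square with $n$ points on its top and bottom. Write $\star$ for stacking, $\boxtimes$ for juxtaposition, and $e_i$ for the cup-cap tangles. A \emph{turnback} is an arc joining adjacent points on one side.

\begin{prop}[\cite{CK}; see \cite{Hog} for these conventions]\label{prop:CK}
There are complexes $P_n$ over $\bn_n^n$, with maps $1_n\to P_n$, that kill turnbacks on both sides and categorify the Jones--Wenzl projectors. The cone of $1_n\to P_n$ is built from tangles with turnbacks, and these properties determine $P_n$ up to homotopy. One may take $P_{n+1}$ to be a one-sided twisted complex whose terms are, up to homological shift, $P_n\boxtimes1$ and
\begin{equation}\label{eq:CK}
q^s(P_n\boxtimes 1)\star e_ne_{n-1}\cdots e_{n+1-r},\qquad 1\le r\le n,\quad s>0,\quad s\equiv\pm r \pmod{2n+2}.
\end{equation}
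It begins with the saddle map $q(P_n\boxtimes1)\star e_n\to P_n\boxtimes 1$.
\end{prop}

By uniqueness, the reflections of this recursion also hold. By induction, $P_n$ is built from terms $q^sw$, finitely many for each $s$, where $w$ is a word of length at most $s$ in the $e_i$.

A \emph{network} $\nu$ is a closed crossingless diagram on a union of spheres, together with disjoint squares that it crosses in parallel strands. Let $\kappa(\nu)$ be its number of circles. Let $\ev\nu$ be the complex obtained by inserting a projector in each square and applying $\Kh$. Each letter $e_i$ is one saddle, so it changes the number of circles by at most one. Therefore
\begin{equation}\label{eq:net}
\ev\nu\text{ is locally finite, and }\ev\nu\ge-\kappa(\nu).
\end{equation}
Its Euler characteristic is the Temperley--Lieb evaluation of $\nu$ with loop value $q+q^{-1}$.

\subsection{Quotients and bar constructions}\label{ss:quot}
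Let $\cI\subset\cA$ be a full subcategory of a dg category, with Drinfeld quotient $\bar\cA$ \cite{Dr}. A left module $L$ induces an $\bar\cA$-module
\[
\bar L(a)\simeq\Cone\big(\cA(-,a)\otimes_{\cI}L\to L(a)\big),
\]
which is acyclic on $\cI$. The same holds for a right module $N$. Tensoring this cone with $N$ gives
\begin{equation}\label{eq:quot}
\Cone\big(N\otimes_{\cI}L\to N\otimes_{\cA}L\big)\simeq\bar N\otimes_{\bar\cA}\bar L .
\end{equation}
These constructions are natural in $(\cI,\cA,N,L)$.

Suppose that $\cR$ is a dg category with a quasi-equivalence to $\bigotimes_s\bn_{n_s}^{n_s}$. An $\cR$-module $L$ can be evaluated on $P=\bigotimes_sP_{n_s}$, by tensoring with the right module that $P$ represents. We denote the result by $L\ev P$.

\begin{lem}\label{lem:recog}
Let $\phi\colon\cR\to\cA$ be a dg functor that sends the identity tangle to $a$, and sends every tangle with a turnback into $\cI$. Suppose that $\cA(i,\phi-)\ev P\simeq0$ for all $i\in\cI$. Then the maps $\bar L(a)\to\bar L\ev P\leftarrow L\ev P$ are quasi-isomorphisms for every $L$.
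\end{lem}
\begin{proof}
The cone of the first is built from values of $\bar L$ on $\cI$. The cone of the second is built from the complexes $\cA(i,\phi-)\ev P$.
\end{proof}

Call a dg category $\cE$ \emph{connected} if it has finitely many objects, its morphism complexes are locally finite and $\ge0$, and the identities form a basis of their homology in $q$-degree zero.

\begin{lem}\label{lem:bar}
Let $N,L$ be locally finite modules over a connected $\cE$.
\begin{enumerate}
\item The homology of $N\otimes_\cE L$ is a subquotient of $\bigoplus_rH(N)\otimes H(\cE)_{>0}^{\otimes r}\otimes H(L)$, where the tensors run over composable strings. It is locally finite, with Euler characteristic $\chi_q(N)\,\chi_q(\cE)^{-1}\chi_q(L)$, a product of matrices.
\item Suppose that $\cE$ has one object and $N,L\ge0$. In $q$-degree zero, the homology of $N\otimes_\cE L$ is that of $N\otimes L$. A map of such triples that is a $d$-equivalence on each member induces a $d$-equivalence of tensor products.
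\end{enumerate}
\end{lem}
\begin{proof}
Filter by bar length. The second page of the spectral sequence is $\mathrm{Tor}^{H(\cE)}(H(N),H(L))$, which is computed by the reduced bar complex displayed in (1). Only finitely many $r$ contribute to each $q$-degree. All the claims follow, the formula by summing a geometric series.
\end{proof}

\section{The $3$-manifold invariant}

\subsection{Fillings}

\begin{defn}
A \emph{filling} of $(M,c)$ is a pair $x=(B,F)$. Here $B\subset\operatorname{int}M$ is a finite disjoint union of closed balls, and $F\subset M\setminus\operatorname{int}B$ is a compact surface with $F\cap\partial M=c$. We write $x\le x'$ if each component of $B$ is either a component of $B'$ or interior to one, $F$ is transverse to $\partial B'$, and $F'=F\setminus\operatorname{int}B'$. Put
\[
V(x)=q^{-\chi(F)}\Kh(F\cap\partial B).
\]
\end{defn}

A surface in a punctured ball separates it, and so is orientable. Thus for $x\le x'$ the cobordism $F\cap B'$ gives a map $V(x)\to V(x')$ of degree zero, and $V$ is a functor. Let $X_j$ be the space of chains $x_0\le\dots\le x_j$, where the pattern of shared balls is required to be locally constant. The modules $V(x_0)$ form a local system on $X_j$.

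\begin{defn}
$Z(M;c)$ is the diagonal of the bisimplicial module of singular chains on $X_\bullet$ with coefficients in $V$.
\end{defn}

A map of such simplicial spaces that respects $V$, and is a weak equivalence for each $j$, induces a quasi-isomorphism. We use this throughout.

\begin{prop}\label{prop:basic}
\begin{enumerate}
\item $Z$ takes disjoint unions to levelwise tensor products, and the singular simplicial group of $\mathrm{Diff}^+(M,c)$ acts on $Z(M;c)$.
\item For a ball, evaluating cobordisms gives a quasi-isomorphism $Z(D^3;c)\to\Kh(c)$.
\item $H_0Z(M;c)\cong\Sk(M;c)$.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) is immediate from the definition.

For (2), consider the fillings whose balls lie within radius $1/2$ and whose surface is radial outside that radius. By uniqueness of collars, they compute $Z(D^3;c)$. All of them are $\le y$, where $y$ consists of the ball of radius $3/4$ and the radial surface. So their inclusion is homotopic to a map that factors through $V(y)=\Kh(c)$, and $V(y)\to H_*Z(D^3;c)$ is onto. Evaluation is a left inverse.

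For (3), note that $H_0$ is the quotient of $\bigoplus_xV(x)$ by isotopies and by the maps $V(x)\to V(x')$. Filling the balls with dotted disks gives a map to $\Sk(M;c)$, because the skein module of a ball is $\Kh$, compatibly with cobordisms. Conversely, removing a small ball around each dot turns a dotted surface into an element of some $V(x)$. The skein relations are supported in balls, so they hold in $H_0$. The two maps are mutually inverse.
\end{proof}

\subsection{Cutting}
Let $J$ be an open interval and $Y\times\bar J\subset M$ a product region. Assume that it meets $\partial M$ in $\partial Y\times\bar J$ and meets $c$ in $p\times\bar J$. Let $\Lambda$ be a set of \emph{labels}, with a surjection to the set of tangles in $(Y,p)$.

Let $X_{j,r}$ be the space of chains in $X_j$ together with levels $t_0<\dots<t_r$ in $J$ and labels $\lambda_0,\dots,\lambda_r$. We require that $B_j$ misses each $Y\times t_i$, and that $F_0$ is flat along $Y\times t_i$ with trace $\lambda_i$. The labels are discrete. The levels may have either the usual or the discrete topology.

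\begin{lem}\label{lem:cut}
The map $\|X_{j,\bullet}\|\to X_j$ is a weak equivalence.
\end{lem}
\begin{proof}
Choose a contractible open neighborhood of each tangle. Enlarge $X_{j,r}$ by requiring only that $F_0$ be transverse to $Y\times t_i$, with trace in the neighborhood of $\lambda_i$. By \S\ref{ss:conv}, this does not change the weak homotopy type, and the conditions are now open.

Let $X'_j\subset X_j$ consist of the chains for which $B_j$ misses some level. For such a chain, the set of levels that miss $B_j$ and are transverse to $F_0$ is open, and it is non-empty by Sard's theorem. In particular it has no largest element. Proposition \ref{prop:flag} shows that $\|X_{j,\bullet}\|\to X'_j$ is a weak equivalence.

The map sending a chain to $B_j$ is a fibration, and $X'_j$ is the preimage of the set of configurations of balls that miss some level. It suffices to show that the inclusion of this set is a weak equivalence. We may check this on the principal bundle of parametrized balls. Precomposing with homotheties shrinks each ball into itself, so it preserves the subset. It also moves any compact family into the subset, since small enough balls have projections to $J$ of total length less than that of $J$.
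\end{proof}

\section{The surface invariant}

\subsection{Dg categories and gluing}

\begin{defn}
The objects of $\cD(Y,p)$ are the tangles in $Y$ with boundary $p$. To define the morphisms from $S$ to $T$, consider pairs $(\ell,x)$, where $\ell\ge0$ and $x$ is a chain of fillings of $Y\times\R$ with side boundary $p\times\R$. We require the balls to lie in $Y\times(0,\ell)$, and the surfaces to be the product on $S$ below height $0$ and the product on $T$ above height $\ell$. Take chains with coefficients in $q^{|p|/2}V$ as before. Composition is concatenation, with lengths adding.
\end{defn}

Concatenation is strictly associative and unital. We obtain a category enriched in simplicial modules, and hence a dg category. Increasing $\ell$ and then rescaling shows that
\[
\cD(Y,p)(S,T)\simeq q^{|p|/2}Z\big(Y\times I;\,S\cup(p\times I)\cup T\big).
\]
Thus $H_0\cD(Y,p)=\bn(Y,p)$. If $Y$ is a union of disks, then $\cD(Y,p)\to\bn(Y,p)$ is a quasi-equivalence by Proposition \ref{prop:basic}.

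Suppose that $Y\subset\partial M$ is a subsurface, and that $c$ is a tangle in the rest of $\partial M$ with boundary $p$. Attach a neck $Y\times[0,\ell]$ of variable length, and proceed in the same way. This gives a $\cD(Y,p)$-module $Z(M;c,-)$ with values $Z(M;c\cup S)$. It is a left or a right module according to the direction of the neck. Disjoint subsurfaces give commuting actions. This agrees with the action of their union, because forgetting that the lengths are equal is a weak equivalence.

If $Y'\subset Y$, then extension by a fixed tangle in $Y\setminus Y'$ gives a dg functor $\cD(Y')\to\cD(Y)$. Restriction along it recovers the module for $Y'$ up to quasi-isomorphism.

\begin{thm}\label{thm:glue}
If $M=M_1\cup_YM_2$ and $c=c_1\cup_pc_2$, then
\[
Z(M;c)\simeq q^{|p|/2}\,Z(M_1;c_1,-)\otimes_{\cD(Y,p)}Z(M_2;-,c_2),
\]
compatibly with the actions of subsurfaces disjoint from $Y$.
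\end{thm}
\begin{proof}
Concatenation maps the bar construction to the chains on the space of fillings of $M_1\cup(Y\times[0,\ell])\cup M_2$, with $\ell$ variable. The target is quasi-isomorphic to $Z(M;c)$. The shift accounts for the Euler characteristic $|p|/2$ of a tangle in $Y$.

Use the semi-simplicial bar construction, and restrict to positive lengths. This changes no homotopy type. After rescaling the neck, the term of bar degree $r$ is then the chain complex of $X_{\bullet,r}\times(0,\infty)$, with the tangles themselves as labels. Now apply Lemma \ref{lem:cut}. All the maps commute with attaching necks elsewhere.
\end{proof}

Self-gluing is the case $M_2=Y\times I$, attached along both ends. Also, a tangle $W$ in $\partial\Sigma\times I$ defines a bimodule $Z(\Sigma\times I;-,W,-)$, and Theorem \ref{thm:glue} shows that stacking tangles corresponds to tensoring these bimodules.

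\subsection{Diffeomorphisms}

\begin{thm}\label{thm:diff}
There is a functor from $B\mathrm{Diff}^+(\Sigma,p)$ to the $\infty$-category of dg categories, localized at the quasi-equivalences, which takes the base point to $\cD(\Sigma,p)$ and extends the geometric action on tangles.
\end{thm}
\begin{proof}
Define $\cD^{(n)}$ like $\cD(\Sigma,p)$, but use continuous $\Delta^n$-families of tangles as objects and spaces of $\Delta^n$-families of chains for morphisms. The inclusion $\cD^{(0)}\to\cD^{(n)}$ of constant families is a quasi-isomorphism on morphisms, since $\Delta^n$ is contractible. Every family of tangles is isotopic to a constant one, and the trace of the isotopy is invertible in $H_0$. So the inclusion is a quasi-equivalence, and hence so is every simplicial operator.

The discrete group $G_n$ of continuous maps $\Delta^n\to\mathrm{Diff}^+(\Sigma,p)$ acts strictly on $\cD^{(n)}$, compatibly with these operators. This gives a functor on the Grothendieck construction of $[n]\mapsto BG_n$ that takes all morphisms to quasi-equivalences. By Thomason's theorem \cite{Tho}, the nerve of that category is $B\mathrm{Diff}^+(\Sigma,p)$.
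\end{proof}

\subsection{Comparison with the bordered invariants}
Let $\Gamma$ be a system of arcs, disjoint from $p$, that cuts $\Sigma$ into disks. Cutting $\Sigma\times I$ along the walls $\Gamma\times I$ gives a union of balls. For tangles $w,w'$ in the two copies of the walls, let $K(S,T;w,w')$ be the skein module of these balls, with the grading shift of \cite{HRW}. The category $\cC(\Sigma,p;\Gamma)$ of \cite[\S4]{HRW} contracts $K$ with one bar complex for each wall, and composes by stacking and the shuffle product.

By the Eilenberg--Zilber theorem, $\cC(\Sigma,p;\Gamma)$ is quasi-equivalent to the dg category of the simplicial linear category
\[
\cB_r(S,T)=\bigoplus_{w_0,\dots,w_r}K(S,T;w_0,w_r)\otimes\bn(w_0,w_1)\otimes\dots\otimes\bn(w_{r-1},w_r).
\]
To make stacking strictly associative, we take each $w_i$ to consist of a word of composable tangles for each wall. This changes the bar complexes only by quasi-isomorphisms.

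\begin{thm}\label{thm:compare}
The dg categories $\cC(\Sigma,p;\Gamma)$ and $\cD(\Sigma,p)$ are quasi-equivalent. The equivalence extends to the bimodules of tangles along marked boundary intervals, and respects their composition maps.
\end{thm}
\begin{proof}
The case $\Gamma=\emptyset$ is Proposition \ref{prop:basic}(2). Otherwise, choose a band $\Gamma\times\bar J$. Let $O$ be the set of tangles that are standard products in this band. We restrict both categories to $O$, which contains a tangle from every isotopy class.

Let $Q$ be the category of non-empty finite subsets $\bt\subset J$, with a morphism $\bt\to\bt'$ when $\bt'\subset\bt$. Define $\cD_\bt$ like $\cD$, with the following changes. The balls must miss the walls at the levels in $\bt$, and the surfaces must be flat along them. Each wall carries a word and a \emph{placement} of it. A placement is an ordered sequence of disjoint open subintervals of $(0,\ell)$, one for each letter. The trace of the surface on the wall must consist of the rescaled letters, joined by vertical strands.

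Placements can be stacked, so $\cD_\bt$ is a simplicial linear category. Forgetting walls gives compatible functors $\cD_\bt\to\cD_{\bt'}\to\cD$. For fixed words, the lengths and placements form a convex set, and the walls cut $\Sigma\times I$ into balls. By Proposition \ref{prop:basic}(2),
\[
\cD_\bt\longrightarrow\pi_0\cD_\bt=\cB_{|\bt|-1}
\]
is a weak equivalence, and it is natural in $\bt$.

The functor $Q\to\Delta^{\mathrm{op}}$ that sends $\bt$ to its underlying ordered set is homotopy cofinal. Indeed, the comma category under $[r]$ consists of the sets $\bt$ with a monotone map to $[r]$. It is the face poset of the order complex of $J\times[r]$, where $(t,i)<(t',i')$ if $t<t'$ and $i\le i'$. This poset is directed, and so is contractible.

Simplicial linear categories with object set $O$ are the simplicial algebras of an algebraic theory. In their model structure, homotopy colimits over $\Delta^{\mathrm{op}}$ are computed separately on each morphism complex \cite[\S\S5.5.8--5.5.9]{Lur}. Taking homotopy colimits in this model category, we obtain
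\[
\cB_\bullet\simeq\hocolim_{\bt\in Q}\cB_{|\bt|-1}\simeq\hocolim_{\bt\in Q}\cD_\bt\longrightarrow\cD .
\]
Cofinality also applies to diagrams of complexes. So on morphisms from $S$ to $T$, this composite is identified with $\hocolim_Q\big(\cD_\bt(S,T)\big)\to\cD(S,T)$. That map is a quasi-isomorphism by Lemma \ref{lem:cut}, applied with discrete levels and with words as labels, after fixing $\ell$ and one placement of each word.

For the bimodules, allow $p$ to vary, and let the marked boundary intervals also carry placed words. The categories are then graded by these boundary words. Their homogeneous components are the bimodules, and their compositions are the composition maps. The argument applies unchanged to such graded categories. For fixed $S,T$ the equivalence is also natural in the boundary tangle, because the cuts commute with attaching necks along the marked intervals.
\end{proof}

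\section{State sums}\label{s:state}

\subsection{Spinal surfaces}
Let $M$ have a handle decomposition without $3$-handles. Write $H$ for the union of the $0$- and $1$-handles, and $\An_e\subset\partial H$, for $e\in E$, for the attaching annuli of the $2$-handles. We arrange that $c$ lies in $\partial H$ away from the annuli, that $c$ and the annuli run along the $1$-handles as products, and that each annulus runs over some $1$-handle.

Let $D$ be the union of the co-core disks of the $1$-handles. Their \emph{feet} form two copies $D^\pm$ of $D$. The arcs in which the annuli meet the feet are \emph{gates}, and these cut the annuli into \emph{strips}. In every strip, fix a square that spans the annulus.

For a \emph{coloring} $n\in\N^E$, put $|n|=\sum n_e$, and let $c_n$ consist of $n_e$ parallel cores in each $\An_e$. Consider tangles in $D$ whose boundary is given by $c\cup c_n$, and let $m$ be their number of arcs. An arc is \emph{returning} if both of its ends lie in one gate. A tangle is \emph{normal} if it has no circles and no returning arcs. Let $\cN(n)$ be the finite set of isotopy classes of normal tangles.

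Placing $t$ in $D^+$ and $u$ in $D^-$ gives a network on the boundaries of the $0$-handles, with complex $K(t,u)$ and with $\kappa(t,u)$ circles. It also gives a network on the boundaries of the $1$-handles, with complex $\Theta(t,u)$. Both complexes are acyclic if $t$ or $u$ has a returning arc, since an innermost such arc is a turnback on a projector.

Each $t\in\cN(n)$ determines a \emph{spinal surface} $F_t$, in the terminology of \cite{FKB}. It consists of $n_e$ disks in each $2$-handle, $t\times I$ in the $1$-handles, and disks in the $0$-handles. Thus $\chi(F_t)=|n|-m+\kappa(t,t)$. The Turaev--Viro weight of $n$ is
\begin{equation}\label{eq:TV}
\TV(n)=\prod_e[n_e+1]\sum_{t,u\in\cN(n)}\chi_qK(t,u)\cdot(\chi_q\Theta)^{-1}(t,u),
\end{equation}
where the inverse is that of a matrix indexed by $\cN(n)$. For the decomposition dual to an ideal triangulation, with $c=\emptyset$, the set $\cN(n)$ has at most one element. The sum of the weights is then the familiar expression
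\begin{equation}\label{eq:TVtri}
\sum_{n\text{ admissible}}\ \prod_{\text{edges}}[n_e+1]\prod_{\text{faces}}\theta^{-1}\prod_{\text{tetrahedra}}\Tet .
\end{equation}

\subsection{Handlebodies}
Let $\cR$ be the dg category of the union of the squares. It acts on $Z(H;c\cup c_n)$, with the tangles in the squares as the variable. Let $W(n)$ be the value of this module on the projectors. This definition, and the next result, make sense for any handlebody with such a system of annuli.

\begin{prop}\label{prop:hb}
There is a connected dg category $\bar\cB$, with objects $\cN(n)^2$, such that
\begin{equation}\label{eq:hb}
W(n)\simeq q^{2m}K\otimes_{\bar\cB}\Theta .
\end{equation}
The complex $W(n)$ is locally finite, and its Euler characteristic is the sum over $t,u$ in \eqref{eq:TV}. Moreover $W(n)\ge\min_{t\in\cN(n)}(m-\kappa(t,t))$. In particular, $W(n)$ is acyclic if $\cN(n)$ is empty.
\end{prop}
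\begin{proof}
Apply Theorem \ref{thm:glue} along the feet. The squares are disjoint from the feet, so this is an equivalence of $\cR$-modules. Every complex in the resulting bar construction belongs to a union of balls, and may be replaced by its $H_0$. Evaluating on the projectors gives $W(n)\simeq q^{2m}K\otimes_\cB\Theta$, where $\cB=\bn(D^+\sqcup D^-)$.

Let $\cI\subset\cB$ consist of the tangles with a returning arc. Both modules are acyclic on $\cI$. By \eqref{eq:quot} we may pass to $\bar\cB$, and by delooping we may keep only the normal tangles. This proves \eqref{eq:hb}.

The category $\bar\cB$ is a tensor product of two copies of the corresponding quotient for $D$. Apply Lemma \ref{lem:recog} to the functor that attaches a square at each gate. It shows that the morphism complexes of this quotient are $q^m\Theta(t,u)$. They are locally finite and $\ge\dist(t,u)$ by \eqref{eq:net}. Strings of morphisms from $t$ to itself through circle-free objects of $\cI$ have positive degree. So the quotient does not change the degree zero endomorphisms, and $\bar\cB$ is connected.

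Lemma \ref{lem:bar} now gives local finiteness. In the Euler characteristic, $\chi_q\Theta$ occurs once and $(q^m\chi_q\Theta)^{-1}$ occurs twice, which gives the stated formula. Finally, a string that runs from $K(t,u)$ to $\Theta(t',u')$ has degree at least
\[
2m-\kappa(t,u)+\dist(t,t')+\dist(u,u')+\big(\dist(t',u')-m\big).
\]
By the triangle inequality this is at least $m-\kappa(t,u)+\dist(t,u)$, which is at least $m-\kappa(t,t)$.
\end{proof}

\subsection{The weight filtration}

\begin{thm}\label{thm:filt}
Up to quasi-isomorphism, $Z(M;c)$ has an exhaustive increasing filtration indexed by $w\in\N$, with subquotients $\bigoplus_{|n|=w}\Gr(n)$. Each $\Gr(n)$ is locally finite, and
\[
\chi_q\Gr(n)=\TV(n),\qquad \Gr(n)\ge\min_{t\in\cN(n)}\big(-\chi(F_t)\big).
\]
\end{thm}
\begin{proof}
Let $\cA=\cD(\bigsqcup_e\An_e,\emptyset)$. By Theorem \ref{thm:glue}, $Z(M;c)\simeq N\otimes_\cA L$, where $L$ is the module of $H$ and $N$ is the module of the $2$-handles. Let $\cA_w$ be the full subcategory of curves with at most $w$ essential components. Filter by the subcomplexes $N\otimes_{\cA_w}L$. By \eqref{eq:quot}, the subquotients are $\bar N\otimes_{\bar\cA}\bar L$, where $\bar\cA=\cA_w/\cA_{w-1}$. By delooping, we need only the objects $c_n$ with $|n|=w$.

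Fix such an $n$. Inserting tangles into the squares of $c_n$ gives a functor $\cR\to\cA_w$, and it sends tangles with turnbacks into $\cA_{w-1}$. Suppose that $n'_e<n_e$ for some $e$. Cut the solid tori $\An_e\times I$ into handles along the gates. In a foot with $n_e$ points in its gate and only $n'_e$ other points, every tangle has a returning arc. So Proposition \ref{prop:hb}, with $c_{n'}$ in the role of $c$, gives $\cA(c_{n'},-)\ev P\simeq0$.

Lemma \ref{lem:recog} therefore applies, as does its analogue for right modules. It also follows that $\bar\cA(c_{n'},c_n)\simeq0$ for distinct $n,n'$ of weight $w$. Hence the subquotient is the sum of the complexes
\begin{equation}\label{eq:Gr}
\Gr(n)=\bar N(c_n)\otimes_{\cE(n)}\bar L(c_n),\qquad\cE(n)=\bar\cA(c_n,c_n).
\end{equation}

We compute the three factors using Lemma \ref{lem:recog}. First, $\bar L(c_n)\simeq W(n)$. Second, $\bar N(c_n)$ is the network of closed-up projectors. It is $\ge-|n|$, with Euler characteristic $\prod[n_e+1]$.

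Third, $\cE(n)$ is the complex $W$ of the solid tori $\An_e\times I$, with projectors on both the top and the bottom annulus. Projectors may be inserted on both because $\bar\cA$ is acyclic on $\cA_{w-1}$ in each variable. Here there is exactly one normal tangle. There are equally many $0$- and $1$-handles, and each carries a closed-up projector, so $K\simeq\Theta$. Proposition \ref{prop:hb} gives $\chi_q\cE(n)=1$ and $\cE(n)\ge0$. By Lemma \ref{lem:bar}(2), the homology in degree zero is one-dimensional. It is spanned by the identity, since the algebra is non-zero. Thus $\cE(n)$ is connected, and Lemma \ref{lem:bar} applied to \eqref{eq:Gr} finishes the proof.
\end{proof}

\begin{cor}\label{cor:sum}
Suppose that for every $d$ there are only finitely many spinal surfaces with boundary $c$ and $-\chi\le d$. Then $Z(M;c)$ is locally finite, and $\chi_qZ(M;c)=\sum_n\TV(n)$. \qed
\end{cor}

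For example, let $\Sigma$ be closed of genus $g\ge2$, and thicken a cell decomposition of it. The closed spinal surfaces in $\Sigma\times I$ are the unions of parallel copies of $\Sigma$. Every cell contributes $[n+1]^{\pm1}$, so $\chi_qZ(\Sigma\times I)=\sum_{n\ge0}[n+1]^{2-2g}$.

\section{Finiteness}\label{s:finite}

We now prove Theorem \ref{thm:B}. Clearly (1) implies (2). The next proposition and Corollary \ref{cor:sum} show that (3) implies (1), and give the state sum. The use of angles follows Casson and Lackenby \cite{Lac}.

\begin{prop}\label{prop:eff}
Let $M$ be irreducible, with non-empty boundary and no incompressible torus. Then $M$ has a handle decomposition that satisfies the hypothesis of Corollary \ref{cor:sum} for every $c$.
\end{prop}
\begin{proof}
If $M$ is a handlebody, use no $2$-handles. Otherwise, by Thurston's hyperbolization theorem \cite{Kap}, $M$ is uniformized by a convex cocompact Kleinian group $G$. By Brooks' theorem (\cite{Br}; see \cite[Theorem 2.14]{FPS}), we may deform $G$ so that its conformal boundary has a circle packing with triangular interstices. Then $G$, together with the reflections in the circles and in the dual circles, generates a non-uniform lattice. The Epstein--Penner construction \cite{EP} gives a locally finite tessellation of $\mathbb H^3$ by finite-sided convex ideal polyhedra, invariant under this lattice. Its vertices are parabolic points of the lattice. All non-trivial elements of $G$ are loxodromic, so $G$ acts freely on the cells and on the ideal vertices.

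Let $C$ be a closed metric neighborhood of the convex hull of the limit set of $G$, with radius chosen so that no cell is tangent to $\partial C$. Then $C/G\cong M$. Finitely many orbits of cells meet $C$, each in a compact convex set. Dually we obtain a handle decomposition of $M$. Its $0$-, $1$- and $2$-handles are the orbits of polyhedra, faces and edges that meet $C$.

A strip in a $0$-handle corresponds to an edge of a polyhedron. Give it the exterior dihedral angle as its length. For a circle $\gamma$ of a spinal surface $F$ on the boundary of a $0$-handle, let $\alpha(\gamma)$ be the total length of the strips that it traverses. The interior angles around each edge sum to $2\pi$. Substituting this into $\chi(F)=|n|-m+\kappa$ gives
\begin{equation}\label{eq:GB}
-2\pi\chi(F)=\sum_\gamma\big(\alpha(\gamma)-2\pi\big)+\pi\,|c\cap\partial D| .
\end{equation}

The number of circles that contain part of $c$ is bounded in terms of $c$. Any other circle is a closed walk without backtracking in the dual graph of a polyhedron, and so contains a simple cycle. By Rivin's theorem \cite{Riv}, a simple cycle has length at least $2\pi$, with equality only if it surrounds a single vertex. Thus $\alpha(\gamma)>2\pi$ unless $\gamma$ goes exactly once around a vertex, in which case we call it a \emph{corner circle}. The possible lengths form a discrete set. So there is an $\epsilon>0$ with $\alpha-2\pi\ge\epsilon\alpha$ whenever $\alpha>2\pi$.

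Now suppose that $-\chi(F)\le d$. By \eqref{eq:GB}, the circles that are not corner circles traverse a bounded number of strips in total. Here and below, bounds depend only on $c$ and $d$.

For a polyhedron $R$ with a vertex $z$, let $\mu(R,z)$ be the number of corner circles around $z$. It is zero if $R$ misses $C$. Suppose that $R$ and $R'$ share a face containing $z$, and count the arcs in that face which join its two edges at $z$. This count differs by a bounded amount from each of $\mu(R,z)$ and $\mu(R',z)$. Hence these two numbers differ by a bounded amount.

Infinitely many polyhedra have $z$ as a vertex. Only finitely many of them meet $C$, because $z$ has trivial stabilizer in $G$. So every pair $(R,z)$ is joined by a chain of adjacent pairs to one with $\mu=0$. Only finitely many orbits of pairs meet $C$, so all the numbers $\mu(R,z)$ are bounded. Therefore $|n|$ is bounded, which leaves finitely many spinal surfaces.
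\end{proof}

It remains to show that (2) implies (3). The argument is in the spirit of \cite{AF}.

\begin{prop}
If $M$ is irreducible and contains an incompressible torus, then $\Sk(M;\emptyset)$ is infinite-dimensional in degree zero.
\end{prop}
\begin{proof}
The skein relations preserve the class of a surface in $H_2(M;\Z/2)$. Consider the summand of class zero. Its surfaces separate, and so are orientable. Give a component the weight $1$ if it is a once-dotted sphere or an undotted incompressible torus, the weight $2$ if it is an undotted compressible torus, and the weight $0$ otherwise. Send a surface to the product of its weights, times the isotopy class of the union of its incompressible tori.

This assignment respects the sphere and two-dot relations. Consider cutting a neck on a component $S$. If the curve is essential and $S$ has genus at least two, then all terms vanish. If it is essential and $S$ is a torus, then both sides have weight $2$ when $S$ is undotted, and $0$ otherwise. If the curve is inessential, then $S$ becomes a sphere together with a surface $S'$ homotopic to $S$, and the weights agree. The sphere bounds a ball, which contains no incompressible component. So if $S$ is an incompressible torus, it is isotopic to $S'$ in the complement of the other incompressible tori.

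We therefore have a linear map on this summand. It shows that the unions of $2j$ parallel copies of an incompressible torus, for $j\ge0$, are linearly independent.
\end{proof}

\section{The 3D index}\label{s:index}

\subsection{The reduced complex}
Fix disjoint collars of the torus components of $\partial M$. Define $U_j\colon Z(M)\to Z(M)$ by pushing fillings inwards along the $j$-th collar, by a fixed embedding of intervals, and adding a parallel torus in the vacated region. These maps have degree zero and commute strictly.

\begin{defn}
$\widehat Z(M)$ is the iterated cone of the maps $U_j$. Its summand $\widehat Z_0(M)$ is formed by the fillings whose class in $H_2(M;\Z/2)$ lies in the span of the boundary tori.
\end{defn}

Any two systems of collars differ by a diffeomorphism, so these complexes are invariants of $M$.

Let $\cT$ be a $1$-efficient ideal triangulation. We use the dual handle decomposition, chosen to be a product in the collars. A coloring $n$ is \emph{admissible} if $\cN(n)\ne\emptyset$, and we then write $F_n$ for its spinal surface. In each tetrahedron, the arcs of $F_n$ on the faces are those of a unique non-negative combination of normal disks in which some quadrilateral type is absent. Let $\tau_1,\dots,\tau_4$ be the triangle coordinates and $x_1,x_2,x_3$ the quadrilateral coordinates, and let $\tau$ and $\xi$ be their respective sums. Put
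\[
\chi^*(n)=|n|-m+\sum_{\text{tetrahedra}}(\tau+\xi),\qquad
\delta(n)=\sum_{\text{tetrahedra}}(x_1x_2+x_2x_3+x_3x_1).
\]
The function $\chi^*$ is linear in the coordinates, and it equals $\chi$ on embedded normal surfaces.

Let $v_j$ be the coloring of the $j$-th vertex-linking torus. Adding $v_j$ raises the triangle coordinates at that cusp by one, and preserves $\chi^*$, $\delta$ and $\chi(F_n)$. An admissible coloring is \emph{reduced} if some triangle coordinate vanishes at each torus cusp. Every admissible coloring is uniquely the sum of a reduced one and a non-negative combination of the $v_j$.

\subsection{A quadratic degree bound}
The estimate of Theorem \ref{thm:filt} is too weak for a general $1$-efficient triangulation. We need the following improvement of \eqref{eq:net}.

\begin{lem}\label{lem:quad}
The complex of a tetrahedral network with quadrilateral coordinates $0,a,b$ is $\ge ab-\tau-a-b$. Consequently $\Gr(n)\ge\delta(n)-\chi^*(n)$.
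\end{lem}
\begin{proof}
Assume that $a\ge b$. Number the vertices so that the absent quadrilateral separates the edges $12$ and $34$. These edges have colors $\tau_1+\tau_2+a+b$ and $\tau_3+\tau_4+a+b$. Number the strands in the square on the edge $12$, starting from the vertex $1$. On one side of the square, the first $\tau_1+b$ strands run to one neighboring square and the remaining strands run to another. On the other side, the division comes after $\tau_1+a$ strands. Call these two positions the \emph{junctions}.

For a circle-free tangle $t$ in the square, let $\lambda(t)$ be half the sum, over its arcs, of the horizontal distance between their ends. A word of length $r$ in the $e_i$ crosses the vertical lines between consecutive strands $2r$ times, and each closed circle accounts for at least two of these crossings. After delooping, the projector is therefore built from terms $q^st$ with $s\ge\lambda(t)$.

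Replace the projector on the edge $12$ by such a term. The result is acyclic if $t$ has a turnback away from the junctions. Otherwise $t$ has $i$ nested arcs around each junction, for some $i\ge0$, and $a-b$ of its through-strands move $2i$ places. Thus $\lambda(t)=i(i+a-b)$.

The faces $123$ and $124$ form a quadrilateral. Its diagonal from $3$ to $4$ can be drawn through the junctions, and then meets $\tau_3+\tau_4+2i+a-b$ strands. This diagonal and the edge $34$ bound a disk. If $i<b$, the diagonal meets fewer strands than the edge. Every tangle in the disk then has a turnback on the projector of the edge $34$, so the term is acyclic.

If $i\ge b$, then $s\ge ab$. Every circle of the new network contains one of the $\tau+a+b$ arcs in the quadrilateral formed by the other two faces. So the first claim follows from \eqref{eq:net}. The second follows by inserting this bound for $K$ into \eqref{eq:hb} and \eqref{eq:Gr}.
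\end{proof}

The next lemma is the convergence criterion for the index; compare \cite{GHHR}.

\begin{lem}\label{lem:proper}
For each $d$, only finitely many reduced colorings satisfy $\delta-\chi^*\le d$.
\end{lem}
\begin{proof}
Otherwise, rescale their coordinate vectors to unit length and pass to a limit $y$. It is a non-zero, non-negative solution of the normal matching equations. Since $\chi^*$ is linear and $\delta$ is quadratic and non-negative, we have $\delta(y)=0$ and $\chi^*(y)\ge0$. Some triangle coordinate of $y$ vanishes at each torus cusp.

The non-negative solutions with $\chi^*\ge0$ and support contained in that of $y$ form a rational cone. This cone contains a non-zero integer point, which is an embedded normal surface with $\chi\ge0$ and no vertex-linking torus. One of its components contradicts $1$-efficiency.
\end{proof}

\subsection{Stabilization}
Let $\nu$ be a network and $\Omega$ an empty disk region in its complement. Suppose that $\Omega$ is surrounded by $\mu\ge1$ parallel circles of $\nu$, adjacent to it, which pass once through each of the same $k\ge1$ distinct squares. Let $\nu^+$ be obtained by adding a circle inside $\Omega$ and enlarging these squares to contain it. Labeling the new circle by $1$, and then applying the maps $P_n\boxtimes1\to P_{n+1}$, gives a map
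\begin{equation}\label{eq:stab}
q^{\kappa(\nu)}\ev\nu\longrightarrow q^{\kappa(\nu)+1}\ev{\nu^+}.
\end{equation}

\begin{lem}\label{lem:stable}
The map \eqref{eq:stab} is a $2\mu$-equivalence.
\end{lem}
\begin{proof}
Enlarge the squares one at a time, in their order around $\Omega$, using \eqref{eq:CK}. Note that $n\ge\mu$ for each of them. In a term of \eqref{eq:CK}, the first $\min(r,\mu)$ saddles merge distinct circles. Each remaining saddle adds at most one circle. By \eqref{eq:net}, the contribution of this term to the target of \eqref{eq:stab} lies in degrees at least
\[
s+\min(r,\mu)-\max(r-\mu,0).
\]
If $r\ge\mu$, this is at least $2\mu$, because $s\ge r$. If $r<\mu$ and $s\ne r$, then $s\ge2n+2-r$, and it is again at least $2\mu$. It remains to examine the terms with $s=r\le\mu$.

At the first square, the new circle closes the last strand of $P_{n+1}$. The terms with $r\ge2$ become $P_n\star e_{n-1}\cdots e_{n+1-r}$, which are contractible. The leading term and the term with $s=r=1$ form the cone of the saddle map $qP_n\to P_n\otimes A$. This map is an isomorphism onto the summand labeled $x$, modulo the summand labeled $1$. So the inclusion of the summand labeled $1$ into the cone is a homotopy equivalence.

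At each later square, use the reflection of \eqref{eq:CK} in which the letters $e_i$ face the square enlarged just before. A term with $r\le\mu$ has a turnback among the last $\mu+1$ strands. These strands run in parallel into the enlarged projector, so the term is contractible.
\end{proof}

The operation $U_j$ preserves the handles, annuli, feet and squares. On each of them it adds the corresponding part of the torus. The gluing maps of Theorem \ref{thm:glue} are concatenations, so they commute with $U_j$. The operation takes $\cA_w$ into $\cA_{w+|v_j|}$, and it preserves returning arcs. By the naturality of \eqref{eq:quot}, it induces commuting maps $\Gr(n)\to\Gr(n+v_j)$. To have strict commutativity, we compute $\Gr(n)$ over the full subcategory of all curves with $n_e$ essential components in $\An_e$.

\begin{cor}\label{cor:stable}
If $F_n$ contains $\mu\ge1$ copies of the $j$-th vertex-linking torus, then $\Gr(n)\to\Gr(n+v_j)$ is a $(2\mu-\chi(F_n))$-equivalence.
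\end{cor}
\begin{proof}
The zigzag in Lemma \ref{lem:recog} commutes with $U_j$, when the projectors are related by the maps $P_n\boxtimes1\to P_{n+1}$ and their mirror images. On $\bar N(c_n)$, the map is therefore a composite of maps \eqref{eq:stab}.

The complexes $W(n)$ and $\cE(n)$ are tensor products of the form \eqref{eq:hb}, over categories with one object. On each of their three factors, the map is again a composite of maps \eqref{eq:stab}. In every case, the copies of the torus supply the $\mu$ parallel circles. Apply Lemmas \ref{lem:stable} and \ref{lem:bar}(2), first to \eqref{eq:hb} and then to \eqref{eq:Gr}. The normalizing shifts add up to $\chi(F_n)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
For a set $S$ of torus cusps, put $v_S=\sum_{j\in S}v_j$. Filter the vertex $S$ of the cube that defines $\widehat Z(M)$ by weight, shifted by $|v_S|$. The associated graded complex is $\bigoplus_n\Kos(n)$, where $\Kos(n)$ is the total complex of the cube $S\mapsto\Gr(n-v_S)$. Here $\Gr$ is acyclic on inadmissible vectors, so only admissible $n$ contribute. Write $n=n^0+\sum\mu_jv_j$ with $n^0$ reduced.

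Fix a degree $d$. By Lemmas \ref{lem:quad} and \ref{lem:proper}, only finitely many $n^0$ contribute in degrees at most $d$. For each of them, Corollary \ref{cor:stable} shows that $\Kos(n)$ is acyclic in these degrees as soon as some $\mu_j$ is large. Hence $\widehat Z(M)$ is locally finite. The sum of the Euler characteristics over $0\le\mu_j\le\mu$ telescopes, and we obtain
\begin{equation}\label{eq:limit}
\chi_q\widehat Z(M)=\sum_{n^0\text{ reduced}}\ \lim_{\mu\to\infty}\TV\Big(n^0+\mu\sum_jv_j\Big).
\end{equation}
If there are no torus cusps, this proves (1).

Suppose now that all cusps are tori. We evaluate the limit as in \cite{FKB,GvdV}. Put $\sq^{1/2}=-q$ and $(\sq)_r=\prod_{i=1}^r(1-\sq^i)$. In normal coordinates, the formula of \cite{KL} for the tetrahedral network reads
\[
q^{\tau+\xi}\,\Tet=\frac{\prod_{l,i}(\sq)_{\tau_l+x_i}}{(1-\sq)\prod_e(\sq)_{n_e}}
\sum_{r=0}^{\min\tau_l}\frac{(-1)^r\,\sq^{\beta(r,x)}\,(\sq)_{\tau+\xi-r+1}}{\prod_l(\sq)_{\tau_l-r}\prod_i(\sq)_{x_i+r}},
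\]
where $e$ runs over the six edges and
\[
\beta(r,x)=\tfrac12r(3r+1)+r\xi+\tfrac12(x_1x_2+x_2x_3+x_3x_1).
\]
As all the $\tau_l$ tend to infinity, this tends to $(\sq)_\infty^2J(x)/(1-\sq)$, where
\[
J(x)=(\sq)_\infty\sum_{r\ge-\min x_i}\frac{(-1)^r\,\sq^{\beta(r,x)}}{(\sq)_{x_1+r}(\sq)_{x_2+r}(\sq)_{x_3+r}}.
\]
By \cite{GvdV}, $J$ is the symmetric tetrahedron index $J_\Delta$ of \cite{GHRS}. Reindexing the sum shows that adding $1$ to every $x_i$ multiplies $J$ by $q^{-1}$.

Similarly, $q^{n_e}[n_e+1]$ tends to $1/(1-\sq)$. For a face with $m_f$ arcs, $q^{m_f}\theta$ tends to $(\sq)_\infty/(1-\sq)$. There are as many edges as tetrahedra, and twice as many faces, so the constant factors cancel. The limit in \eqref{eq:limit} is therefore $q^{-\chi^*(n^0)}\prod J(x)$.

The summand $\Gr(n)$ lies in the class $n\bmod2$ of $H^1(M,\partial M;\Z/2)\cong H_2(M;\Z/2)$. So the reduced colorings that contribute to $\widehat Z_0(M)$ are those congruent to an even vector modulo $\sum_j\Z v_j$. Adding enough vertex-linking tori makes any even vector admissible. Writing that vector as $n=-2k$, we see that these colorings correspond bijectively to the classes $k\in\Z^E/\Lambda_0$, where $\Lambda_0=\Z^E\cap\sum_j\frac12\Z v_j$.

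Take an admissible representative $n=-2k$. In each tetrahedron, the coordinate of the quadrilateral that separates the opposite edges $e,e'$ is $k_e+k_{e'}+\sigma$, where $\sigma=\tau/2+\xi$. Moreover $\chi^*(n)=|n|-\sum\sigma$. The shift rule for $J$ now gives
\[
\chi_q\widehat Z_0(M)=\sum_{k\in\Z^E/\Lambda_0}\sq^{\sum_ek_e}\prod_{\text{tetrahedra}}J_\Delta(k_{12}+k_{34},\,k_{13}+k_{24},\,k_{14}+k_{23}).
\]
This is the formula for $I_\cT(0)$ in \cite[\S4]{GHRS}. This proves (2), and with it Corollary \ref{cor:inv}. \qed

\end{document}
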